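# Patching rational points on rationally connected varieties over two-dimensional fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be the function field of a curve over a complete discretely valued field, or the fraction field of a complete two-dimensional local domain. For every smooth projective separably rationally connected $F$-variety, we prove that there is only one obstruction to the existence of rational points and to weak approximation: local points must match up to $R$-equivalence. No group action is assumed. We deduce that over $\mathbb C((s,t))$ every nonsingular form of degree $d$ in more than $d^2$ variables has a nontrivial zero. We also deduce that over the function field of a $p$-adic curve every form in sufficiently many variables has a nontrivial zero, and that 30 variables suffice for cubic forms if $p\ne3$.

## 1. Introduction

### 1.1 Setting

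Throughout, $T$ is a complete Noetherian local domain and $F$ is a field of one of two kinds:

* $T$ is a discrete valuation ring and $F$ is the function field of a curve over $\operatorname{Frac}T$;
* $\dim T=2$ and $F=\operatorname{Frac}T$.

The residue field of $T$ is arbitrary. Examples are the finite extensions of $\mathbb C((s))(t)$, $\mathbb Q_p(t)$ and $\mathbb C((s,t))$.

A *model* is a regular integral projective $T$-scheme $S$ with function field $F$ whose reduced closed fibre $Y$ is a divisor with strict normal crossings. Models exist by resolution of excellent surfaces. Blowing up a closed point of a model gives a model.

For any point $\xi\in Y$, put $R_\xi=\widehat{\mathcal O}_{S,\xi}$ and $F_\xi=\operatorname{Frac}R_\xi$. A *branch* is a pair $\wp=(\eta,P)$, where $\eta$ is the generic point of a component of $Y$ and $P$ is a closed point of that component. The *branch field* $F_\wp$ is the completion of $F_P$ along the component. It contains $F_P$ and $F_\eta$. We write $O_\wp$ for its valuation ring.

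For a prime divisor $v$ of $S$, let $F_v$ be the completion of $F$ at $v$. If $v\subset Y$, let $\xi(v)$ be its generic point. Otherwise we call $v$ *horizontal*. It is then finite over $T$ and meets $Y$ in a single point $\xi(v)$. In both cases $F_{\xi(v)}\subset F_v$.

For a projective variety $X$ over a field $K$, *$R$-equivalence* on $X(K)$ is generated by the relations $\varphi(0)\sim\varphi(\infty)$ for $K$-morphisms $\varphi:\mathbb P^1\to X$. We abbreviate "geometrically separably rationally connected" to SRC. In characteristic zero, smooth Fano varieties and geometrically unirational smooth projective varieties are SRC [Ko96].

Call a family $(x_\xi)\in\prod_{\xi\in Y}X(F_\xi)$ **compatible** if $x_\eta\sim x_P$ in $X(F_\wp)$ for every branch $\wp=(\eta,P)$.

### 1.2 Results

**Theorem A.** *Let $X$ be a smooth projective SRC variety over $F$, and let $S$ be any model.*

1. *$X(F)\neq\emptyset$ if and only if a compatible family exists.*
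2. *Let $\Sigma$ be a finite set of prime divisors of $S$. A point $(z_v)\in\prod_{v\in\Sigma}X(F_v)$ lies in the closure of $X(F)$ if and only if there is a compatible family with $x_{\xi(v)}\sim z_v$ in $X(F_v)$ for all $v\in\Sigma$.*

In characteristic zero, this applies to a smooth compactification of any homogeneous space of a connected linear group. It therefore determines the closure of the rational points of such a space with no restriction on the stabilizers.

Let $\mathcal V$ be the set of valuation rings $O$ of $F$ that dominate $T$, and let $O^h$ denote the henselization.

**Corollary B.** *Let $X$ be as in Theorem A. Suppose that $X(\operatorname{Frac}O^h)\ne\emptyset$ for all $O\in\mathcal V$, and that $X(F_\wp)$ is a single $R$-equivalence class for every branch of every model. Then $X(F)$ is nonempty, and it is dense in $\prod_{v\in\Sigma}X(F_v)$ for every finite set $\Sigma$ of prime divisors of a model.*

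**Theorem C.** *Let $k$ be a field of characteristic zero and $F$ a finite extension of $k((s,t))$.*

1. *Let $\mathcal X\to M$ be a smooth projective morphism of $k$-varieties with SRC fibres. If $\mathcal X(L)\to M(L)$ is onto for every finite extension $L$ of $k((s))(t)$, then $\mathcal X(F)\to M(F)$ is onto.*
2. *If $k$ is $C_i$, every nonsingular form of degree $d$ in more than $d^{i+2}$ variables over $F$ has a nontrivial zero. For $d=3$ this holds for all forms.*

For $\mathbb C((s,t))$ the bound $d^2$ is sharp, as $\sum_{0\le i,j<d}s^it^jX_{ij}^d$ shows.

**Theorem D.** *There are integers $N(d)$ and $p_0(d)$, depending only on $d$, with the following property. Let $F$ have characteristic zero and let $T$ have finite residue field of characteristic $p$. A form of degree $d$ in $N$ variables over $F$ has a nontrivial zero in each of these cases:*

1. *$N\ge N(d)$;*
2. *$d=3$, $p\ne3$ and $N\ge30$;*
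3. *the form is nonsingular, $p\ge p_0(d)$ and $N>d^2(d^2+1)/2$.*

Two natural statements remain unproved here. Theorem C does not cover singular forms of degree at least 4, so it does not show that $\mathbb C((s,t))$ is $C_2$. Theorem D does not reach the bound $N>d^3$ that one expects for large $p$. For cubics it is within two of the truth, since $\mathbb Q_p(t)$ has anisotropic cubic forms in 27 variables.

### 1.3 Previous work

*Homogeneous spaces.* Suppose the residue field is algebraically closed of characteristic zero. Colliot-Thélène–Harari [CH] and Izquierdo [Iz] treated tori and torsors under connected groups. Izquierdo–Lucchini Arteche [IL] treated the existence of points on homogeneous spaces with connected or abelian stabilizers. Zhang [Zh], whose paper is our starting point, treated weak approximation for the same spaces. These works rest on abelian duality theorems.

*Patching.* Harbater–Hartmann–Krashen [HHK] proved local-global principles for varieties with a transitive action of a rational group. Gille–Parimala [GP] treated twisted flag varieties. $R$-equivalence over branch fields enters the theory of torsors in [C+1, C+2] and the factorization theorems of [GP]. All these proofs factor elements of an algebraic group.

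*Rationally connected varieties.* Hu [Hu] and Roth–Starr [RS] relate weak approximation to $R$-equivalence by deforming a rational point that is already given. Over complex and real curves, approximation problems of the kind posed in [BW] have recently been treated by analytic methods [DGX, Wu]. We do not use those results.

*Forms.* Over $\mathbb C((s,t))$ the bound $d^2$ was known for diagonal forms [CDLR], and over its finite extensions for quadratic forms [COP]. Over function fields of $p$-adic curves, the quadratic bound 8 is due to Parimala–Suresh [PS] for odd $p$ and to Leep [Le] for all $p$. In higher degree, Pumplün [Pu] proved local solubility results for diagonal forms, and Heath-Brown [HB] described a conditional approach to cubics. A method announced by Wooley was expected to apply to diagonal forms (see [CT]). I know of no published bound in any degree $d\ge3$.

### 1.4 The method

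Let $a,b$ be equations of the two components of $Y$ through a node. Join the local points attached to these components by a very free curve $\varphi$. For large $\mu$, the point $\varphi((a/b)^\mu)$ is close to $\varphi(0)$ along $a=0$ and close to $\varphi(\infty)$ along $b=0$. The two ends of $\varphi$ can be moved independently. Removing the remaining error is then a small perturbation of a linear problem, which splits over the components of $Y$ and does not depend on $\mu$.

The patches are those of [HHK]. The use of rational curves to pass from one local section to another is inspired by Oka theory, in particular by Gromov's gluing of sprays and by [Go].

## 2. Tools

A morphism $\varphi:\mathbb P^1\to X$ is *very free* if $\varphi^*T_X$ is ample. We use the following facts.

**(T1)** Let $K$ be the fraction field of a henselian local domain that is not a field, and let $X/K$ be smooth, projective and SRC. If $x\sim x'$ in $X(K)$, there is a very free $\varphi$ over $K$ with $\varphi(0)=x$ and $\varphi(\infty)=x'$. The case $x=x'$ is allowed.

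Indeed, $K$ is large by Pop [Po]. Apply Kollár's theorem [Ko04, Theorem 23] to two distinct points of $X\times\mathbb P^3$ above $x$ and $x'$, and project.

**(T2)** The evaluation map $\operatorname{Hom}(\mathbb P^1,X)\to X\times X$ at $0,\infty$ is smooth at very free morphisms [Ko96, II.3.5]. With (T1), this shows that $R$-equivalence classes are open over a complete discretely valued field.

**(T3)** A henselian discretely valued field $E$ is separably closed in its completion $K$. Using étale coordinates, it follows that $W(E)$ is dense in $W(K)$ for every smooth $E$-scheme $W$.

**(T4)** Let $O$ be a henselian valuation ring with fraction field $K$ and residue field $\kappa$. Let $\mathcal X/O$ be smooth and projective with SRC closed fibre. Then two $K$-points with the same reduction are $R$-equivalent. If $O$ is discrete, $\mathcal X(K)/R\to\mathcal X(\kappa)/R$ is bijective.

The discrete case is [Ko04, Theorem 2]. Its proof gives the first assertion in general, as follows. Lift the two points to disjoint sections of $\mathcal X\times\mathbb P^m$, with reductions $p_1,p_2$. By [Ko04, Theorem 15], the closed fibre contains a comb of genus zero, smooth at $p_1,p_2$, whose normal bundle $\mathcal N$ satisfies $H^1(\mathcal N(-p_1-p_2))=0$. The Hilbert scheme of curves through the two sections is therefore smooth over $O$ at this comb. Hensel's lemma gives a connected nodal curve of genus zero over $K$ through the two points. The unique chain of its components joining them consists of projective lines over $K$.

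We also need the usual rings attached to open subsets of $Y$. Let $\mathcal I$ be the ideal sheaf of $Y$. For a nonempty irreducible affine open $U\subset Y$, put
$$R_U=\varprojlim\Gamma(U,\mathcal O_S/\mathcal I^m),\qquad F_U=\operatorname{Frac}R_U.$$
The ring $R_U$ is an $\mathcal I$-adically complete regular domain of dimension two, flat over $S$. We have $R_U/\mathcal IR_U=\mathcal O_Y(U)$, and $R_U\subset R_\xi$ for $\xi\in U$. If $R$ is one of $R_U,R_\xi,O_\wp$ and $D$ is a divisor on $S$, then $R(D)$ denotes the fractional ideal induced by $\mathcal O_S(D)$.

## 3. Gluing

A *node* is a point where two components of $Y$ meet. In this section we assume that every component $Y_i$ contains a node, and we let $U_i$ be the complement of the nodes in $Y_i$. The *patches* are the $U_i$ and the nodes. We consider only branches at nodes, written $\wp=(i,P)$. The other branch at $P$ is $\wp^*$.

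**Lemma 3.1.**

1. *If $R$ is the ring of a patch and $0\ne h\in R$, there is an effective divisor $D$ on $S$ with $R(-D)\subset hR$.*
2. *Elements $g_i\in F_{U_i}$ and $g_P\in F_P$ that agree in every $F_\wp$ come from an element of $F$.*

*Proof.* (1) Since $R$ is normal, it suffices to show that no height-one prime $\mathfrak p$ of $R$ maps to the generic point of $S$. Suppose one does. Then $R/(\mathfrak p+\mathcal IR)$ has finite length over $T$, so by completeness $R/\mathfrak p$ is finite over $T$. This ring has dimension one, it contains $T$, and its fraction field contains $F$. Thus $\dim T=1$ and $F$ is finite over $\operatorname{Frac}T$, a contradiction.

(2) By (1), there is a divisor $D$ such that all the given elements lie in the corresponding modules $R(D)$. Put $\mathcal L=\mathcal O_S(D)$. The $g_i$ define a section of $\mathcal L/\mathcal I^m\mathcal L$ away from the nodes.

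At a node $P$, trivialize $\mathcal L$ and put $\Lambda=\mathcal O_{S,P}/\mathcal I^m$, a one-dimensional Cohen–Macaulay ring. Our section lies in its total fraction ring $Q(\Lambda)$. Its image in $Q(\widehat\Lambda)=O_\wp/\mathcal I^m\times O_{\wp^*}/\mathcal I^m$ is the class of $g_P$, which lies in $\widehat\Lambda$. Faithful flatness gives $Q(\Lambda)\cap\widehat\Lambda=\Lambda$, so the section extends across $P$.

We obtain an element of $\varprojlim H^0(S,\mathcal L/\mathcal I^m\mathcal L)$. This module is $H^0(S,\mathcal L)\subset F$ by the theorem on formal functions. ∎

**Lemma 3.2.** *Let $R$ be a domain with fraction field $L$. Let $W\subset\mathbb A^r_L$ be a closed subscheme, and let $g:W\to\mathbb A^m_L$ be smooth at $w\in W(L)$. There are $0\ne h\in R$ and $\sigma\in R[[\theta_1,\dots,\theta_m]]^r$ with $\sigma(0)=0$ such that $w+\sigma$ lies on $W$ and $g(w+\sigma)=g(w)+h\theta$.*

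*Proof.* Cut $W$ by hyperplanes through $w$ so that $g$ becomes étale at $w$. Translate so that $w=0$ and $g(w)=0$. Near the origin, the graph of $g$ is then defined by $r$ polynomial equations in $(\alpha,\beta)\in\mathbb A^r\times\mathbb A^m$ of the form
$$c\,\alpha=\ell(\beta)+(\text{terms of order}\ge2).$$
Here $\ell$ is linear, $c\ne0$, and all coefficients lie in $R$. Substitute $\alpha=c\alpha'$ and $\beta=c^2\theta$, and divide by $c^2$. The result is $\alpha'=\ell(\theta)+(\text{terms of order}\ge2)$, still with coefficients in $R$. Iteration solves it in $R[[\theta]]^r$. Take $h=c^2$ and $\sigma=c\alpha'$. ∎

**Proposition 3.3.** *Let $X/F$ be smooth, projective and SRC. Suppose given $x_i\in X(F_{U_i})$ for each $i$, and $x_\wp\in X(F_P)$ for each $\wp=(i,P)$, such that*
$$x_\wp=x_i\ \text{ in }X(F_\wp),\qquad x_\wp\sim x_{\wp^*}\ \text{ in }X(F_P).$$
*Then there is a point $x\in X(F)$. Given finitely many prime divisors $v$, each with $\xi(v)\in U_{i(v)}$ for some $i(v)$, one can take $x$ arbitrarily close to $x_{i(v)}$ in each $X(F_v)$.*

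*Proof.* Let $n=\dim X$, which we may assume positive. Choose an affine open $X^\circ\subset X$ containing the images of all the $x_i$, with an étale $F$-morphism $q:X^\circ\to\mathbb A^n$. A general linear projection provides one, since $F$ is infinite.

**Step 1: local families.** At each node $P$, use (T1) to choose a very free $\varphi_\wp$ over $F_P$ with $\varphi_\wp(0)=x_\wp$ and $\varphi_\wp(\infty)=x_{\wp^*}$. By (T2), the map $\varphi\mapsto(q\varphi(0),q\varphi(\infty))$ is smooth on an affine neighbourhood of $\varphi_\wp$ in the Hom scheme.

Apply Lemma 3.2 to this map over $R_P$, and to $q$ at $x_i$ over $R_{U_i}$. This gives an element $h$ in the ring $R$ of each patch. By Lemma 3.1, choose an effective divisor $D$ with $R(-D)\subset h\mathcal IR$ for every patch. For $u$ with entries in $R(-D)$, we may substitute $\theta=u/h$ in the power series. We obtain:

* points $x_i[u]\in X^\circ(F_{U_i})$, for $u\in R_{U_i}(-D)^n$, with $q(x_i[u])=q(x_i)+u$;
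* curves $\varphi_\wp[u,u^*]$ over $F_P$, for $u,u^*\in R_P(-D)^n$, whose values at $0$ and $\infty$ have $q$-coordinates $q(x_\wp)+u$ and $q(x_{\wp^*})+u^*$.

We make this choice for one branch at each node, and put $\varphi_{\wp^*}[u^*,u](\tau)=\varphi_\wp[u,u^*](1/\tau)$. If $a,b\in R_P$ define $\wp,\wp^*$ respectively, put $\tau_\wp=a/b$ and $\tau_{\wp^*}=b/a$.

**Step 2: estimates.** Fix $\wp=(i,P)$. Let $\nu$ be the normalized valuation of $F_\wp$, extended to vectors by taking the minimum. Then $\nu(\tau_\wp)=1$.

The series $\sigma$ of Step 1 have coefficients in $O_\wp$. So $x_i[u]$ and $\varphi_\wp[u,u^*](\tau)$ are $F_\wp$-analytic functions of their arguments near the origin, where both take the value $x_i$. Write $\mathbf u=(u,u^*)$. The analytic function
$$\varepsilon_\wp(\mathbf u,\tau)=q\bigl(\varphi_\wp[\mathbf u](\tau)\bigr)-q(x_i)-u$$
vanishes for $\tau=0$, so it is $\tau$ times a convergent power series. Hence there is an integer $c>0$, valid for all branches, such that
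$$\nu(\varepsilon_\wp(\mathbf u,\tau))\ge\nu(\tau)-c,\tag{1}$$
$$\nu\bigl(\varepsilon_\wp(\mathbf u,\tau)-\varepsilon_\wp(\mathbf u',\tau)\bigr)\ge\nu(\tau)-c+\nu(\mathbf u-\mathbf u')\tag{2}$$
whenever all arguments have valuation at least $c$. After increasing $c$, the points $x_i[u]$ and $\varphi_\wp[\mathbf u](\tau)$ with such arguments all lie in one neighbourhood of $x_i$ in $X^\circ(F_\wp)$ on which $q$ is injective.

The constant $c$ does not depend on $D$. Enlarge $D$ so that its multiplicity $d_i$ along each $Y_i$ is at least $c$.

The coordinates of $x_i[u]-x_i$ lie in the ideal of $R_{U_i}$ generated by the entries of $u/h$. Enlarge $D$ along each given divisor $v$ so that all the points $x_{i(v)}[u]$ lie in the prescribed $v$-adic neighbourhood of $x_{i(v)}$.

**Step 3: the linear problem.** Take a nonzero element of $\mathfrak m_T$, and let $Z=\sum z_iY_i$ be the part of its divisor supported on $Y$. All $z_i$ are positive. The rest of the divisor is effective and horizontal, so $Z\cdot Y_i\le0$. Since $Y_i$ meets another component, it follows that $Y_i^2<0$.

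For an integer $e\ge0$ to be chosen, put $D_{i,m}=D+eY_i+mZ$ and
$$A_m=\prod_iR_{U_i}(-D_{i,m})^n\times\prod_{\wp=(i,P)}R_P(-D_{i,m})^n,\qquad B_m=\prod_{\wp=(i,P)}O_\wp(-D_{i,m})^n.$$
Each node contributes two factors to $A_m$, one for each end of its curve. Define $\partial:A_m\to B_m$ by $(\partial u)_\wp=u_i-u_\wp$.

We claim that for large $e$, this map is onto for every $m\ge0$. It is a product of maps indexed by the components, so fix $i$ and filter by the order of vanishing along $Y_i$. On the $l$-th graded piece we get $n$ copies of
$$\Gamma(U_i,\mathcal L)\oplus\bigoplus_P\mathcal L\otimes\widehat{\mathcal O}_{Y_i,P}\longrightarrow\bigoplus_P\mathcal L\otimes\operatorname{Frac}\widehat{\mathcal O}_{Y_i,P},$$
where $\mathcal L=\mathcal O_S(-D_{i,m}-lY_i)|_{Y_i}$ and $P$ runs over the nodes on $Y_i$. The cokernel is $H^1(Y_i,\mathcal L)$. For all $l,m\ge0$,
$$\deg\mathcal L\ge-D\cdot Y_i-eY_i^2.$$
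By Riemann–Roch, one large $e$ makes all these groups vanish. The filtered modules are complete and separated, so the claim follows. Fix such an $e$.

**Step 4: the nonlinear problem.** Choose an integer $\mu\ge c+\max_i(d_i+e+z_i)$. For $u\in A_0$, put
$$\varepsilon(u)_\wp=\varepsilon_\wp\bigl((u_\wp,u_{\wp^*}),\tau_\wp^\mu\bigr).$$
Both $u_\wp$ and $u_{\wp^*}$ lie in $R_P(-D)^n$, so the estimates of Step 2 apply. By (1), $\varepsilon(A_0)\subset B_0$.

If $u-u'\in A_m$, then both $u_\wp-u'_\wp$ and $u_{\wp^*}-u'_{\wp^*}$ lie in $R_P(-mZ)^n$. So they have valuation at least $mz_i$ at $\wp=(i,P)$. By (2) and the choice of $\mu$,
$$u-u'\in A_m\ \Longrightarrow\ \varepsilon(u)-\varepsilon(u')\in B_{m+1}.\tag{3}$$

Start with $u^{(0)}=0$. Suppose that $\partial u^{(m)}-\varepsilon(u^{(m)})\in B_m$. Step 3 gives $u^{(m+1)}\in u^{(m)}+A_m$ with $\partial u^{(m+1)}=\varepsilon(u^{(m)})$. By (3), $\partial u^{(m+1)}-\varepsilon(u^{(m+1)})\in B_{m+1}$. The sequence converges $\mathcal I$-adically to some $u\in A_0$ with $\partial u=\varepsilon(u)$.

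**Step 5: conclusion.** Consider the points
$$x_i[u_i]\in X(F_{U_i}),\qquad \varphi_\wp[u_\wp,u_{\wp^*}](\tau_\wp^\mu)\in X(F_P).$$
The second does not depend on which branch at $P$ is called $\wp$. The equation $\partial u=\varepsilon(u)$ says that the two points have the same $q$-coordinates over $F_\wp$. By Step 2 they are equal in $X^\circ(F_\wp)$. Lemma 3.1(2), applied to their affine coordinates, gives $x\in X^\circ(F)$. It satisfies the approximation conditions by the choice of $D$. ∎

## 4. Proofs of Theorem A and Corollary B

Proposition 3.3 requires rational curves over $F_P$, whereas a compatible family provides them only over $F_\wp$. Blowing up removes this difference.

Let $C$ be a prime divisor of $S$, regular at a closed point $P$, and let $K$ be the completion of $F_P$ along $C$. Put $P_0=P$. Blow up $P_j$, and let $P_{j+1}$ be the point above it on the strict transform of $C$.

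If $a,b$ are regular parameters at $P$ with $C=\{a=0\}$, then $a_j=a/b^j$ and $b$ are regular parameters at $P_j$. For the valuations along $C$, the extension $F_P\subset F_{P_j}$ changes neither the value group nor the residue field. Hence
$$F_{P_0}\subset F_{P_1}\subset\cdots\subset K.$$

**Lemma 4.1.** *The field $E=\bigcup_jF_{P_j}$ is henselian, with completion $K$. If $X/F$ is smooth, projective and SRC, and $x,x'\in X(E)$ are $R$-equivalent over $K$, then they are defined and $R$-equivalent over $F_{P_j}$ for all large $j$.*

*Proof.* An element of $R_{P_j}$ not divisible by $a_j$ has the form $\epsilon b^r+a_jg$ with $\epsilon$ a unit. Since $a_j=a_{j'}b^{j'-j}$, it becomes $b^r$ times a unit in $R_{P_{j'}}$ for $j'>j+r$. It follows that every element of $E$ of positive valuation lies in the maximal ideal of $R_{P_j}$ for all large $j$.

These rings are complete. So every polynomial $\lambda^m+\lambda^{m-1}+c_{m-2}\lambda^{m-2}+\dots+c_0$ whose coefficients $c_l\in E$ have positive valuation has a root in $E$. This characterizes henselian fields [EP, Theorem 4.1.3].

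Very free curves from $x$ to $x'$ form a smooth $E$-scheme, by (T2). It has a $K$-point by (T1), and hence an $E$-point by (T3). That point is defined over some $F_{P_j}$. ∎

**Proof of Theorem A.** A rational point gives a constant compatible family. Since $R$-equivalence classes in $X(F_v)$ are open, both conditions are necessary.

Conversely, take a family as in (2), allowing $\Sigma=\emptyset$. Take open neighbourhoods $\Omega_v$ of the $z_v$, each contained in one $R$-equivalence class. We must find a rational point lying in every $\Omega_v$.

Two operations preserve the hypotheses. First, we may replace any $x_\xi$ by an $R$-equivalent point of $X(F_\xi)$. Second, we may blow up a closed point $P$ and put $x_{\xi'}=x_\xi$ for $\xi'$ above $\xi$, using $F_\xi\subset F_{\xi'}$. Indeed, at a branch of the exceptional curve both points equal $x_P$, and the other branch fields do not change.

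We first arrange that $x_{\xi(v)}\in\Omega_v$ for all $v\in\Sigma$. Blow up until $Y$ and $\Sigma$ together have strict normal crossings. For $v\subset Y$, replace $x_{\xi(v)}$ by $z_v$. For horizontal $v$, apply Lemma 4.1 with $C=v$, $P=\xi(v)$ and $K=F_v$. By (T3), $\Omega_v$ contains a point of $X(E)$. For large $j$, this point is $R$-equivalent to $x_P$ over $F_{P_j}$. Perform these $j$ blow-ups and take it as the new $x_{P_j}$.

Next, by (T3), move each $x_\eta$ slightly so that it is defined over the henselization of $F$ at $\eta$. It is then defined over the function field of an affine étale $S$-scheme to which $\eta$ lifts. The lifting extends to an affine open neighbourhood $U$ of $\eta$ in $Y$, and then to $R_U$ by étaleness. Thus $x_\eta\in X(F_U)$.

We can therefore choose a finite set $\mathcal P$ of closed points such that:

* $\mathcal P$ meets every component, and contains the nodes and the points $\xi(v)$ for horizontal $v\in\Sigma$;
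* $x_\eta\in X(F_U)$ for each component $U$ of $Y\setminus\mathcal P$, where $\eta$ is its generic point.

Apply Lemma 4.1 to each branch $(\eta,P)$ with $P\in\mathcal P$. The field $E$ contains the henselization of $F$ at $\eta$. So for some $j\ge1$, the points $x_\eta$ and $x_P$ are defined and $R$-equivalent over $F_{P_j}$. Perform all these blow-ups. At a node, the two sequences have only their first blow-up in common.

On the new model, assign $x_\eta$ to the strict transform of the component with generic point $\eta$. Its open patch is still $U$. Assign $x_P$ to every exceptional curve above $P$. At a node between two exceptional curves, the two assigned points are equal. The remaining nodes are the points $P_j$ just chosen, where the two assigned points are $R$-equivalent.

Each horizontal $v\in\Sigma$ now meets an exceptional curve away from the nodes, and the point assigned to that curve lies in $\Omega_v$. Proposition 3.3 gives the required rational point. ∎

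To pass from valuations to models we use a standard compactness argument; compare [HHKP].

**Lemma 4.2.** *Let $\mathcal W$ be a scheme of finite type over a model $S$. Suppose that $\operatorname{Spec}O^h\to S$ lifts to $\mathcal W$ for every $O\in\mathcal V$. Then there is a model $S'$ over $S$ such that $\operatorname{Spec}R_\xi\to S$ lifts to $\mathcal W$ for every point $\xi$ of the closed fibre of $S'$.*

*Proof.* Each $O$ is the filtered union of the local rings at its centres on models over $S$, and $O^h$ is the colimit of their henselizations. So there are a model $S_O$, an étale $S_O$-scheme $\mathcal U_O$ to which the centre of $O$ lifts, and an $S$-morphism $\mathcal U_O\to\mathcal W$.

The lifting extends over a dense open subset of the closure of the centre. The valuations centred on this subset form an open neighbourhood of $O$ for the constructible topology, in which $\mathcal V$ is compact. Choose finitely many such neighbourhoods covering $\mathcal V$, and let $S'$ dominate the corresponding models.

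Every point $\xi$ of the closed fibre of $S'$ is the centre of a valuation, so it lifts to one of the $\mathcal U_O$. By Hensel's lemma, so does $\operatorname{Spec}R_\xi$. ∎

**Proof of Corollary B.** Apply Lemma 4.2 to the closure of $X$ in a projective space over a model carrying $\Sigma$. We obtain a model with $X(F_\xi)\ne\emptyset$ for all $\xi$, and this persists under blow-ups. Let nonempty open sets $\Omega_v\subset X(F_v)$ be given. By Lemma 4.1 and (T3), after further blow-ups the points $\xi(v)$ are distinct and we can choose $x_{\xi(v)}\in\Omega_v$. Every family is compatible by hypothesis, so Theorem A applies. ∎

**Example.** Let $k$ be algebraically closed of characteristic zero, and let $F$ be finite over $k((s,t))$ or $k((s))(t)$. Every branch field is isomorphic to $k((b))((a))$. By (T4), used twice, Corollary B applies to every smooth projective SRC variety defined over $k$. Taking a compactification of $\mathrm{SL}_n/G$ shows that $H^1(F,G)\to\prod_{v\in\Sigma}H^1(F_v,G)$ is onto for every finite group $G$.

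## 5. Proof of Theorem C

Let $0\ne\Delta\in k[w_1,\dots,w_r]$ and $B=k[w,1/\Delta]$. Let $\mathcal Y\subset\mathbb P^n_B$ be smooth and projective over $B$, with SRC fibres $\mathcal Y_\alpha$. Two points of $\mathbb P^n(O)$ are *congruent modulo* an element $g\in O$ if they have the same image in $\mathbb P^n(O/g)$.

**Lemma 5.1.** *There are integers $c,c'\ge2$ with the following property. Let $O\supset k$ be a henselian valuation ring with fraction field $K$. Let $\alpha\in O^r$ be such that $\delta=\Delta(\alpha)$ is a nonzero nonunit. Then:*

1. *two points of $\mathcal Y_\alpha(K)$ that are congruent modulo $\delta^c$ are $R$-equivalent;*
2. *if $\alpha'\equiv\alpha\pmod{\delta^{c'}}$, every point of $\mathcal Y_{\alpha'}(K)$ is congruent modulo $\delta^c$ to a point of $\mathcal Y_\alpha(K)$.*

*Proof.* Suppose (1) fails for every $c$, and take a nonprincipal ultraproduct of counterexamples. We get a henselian valuation ring $O^*$ and two points congruent modulo the prime ideal $\mathfrak p=\bigcap_m\delta^mO^*$.

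The localization $O^*_{\mathfrak p}$ is a henselian valuation ring with maximal ideal $\mathfrak p$, and $\delta$ is a unit in it. So $\mathcal Y_\alpha$ is smooth and projective over $O^*_{\mathfrak p}$, and the two points have the same reduction. By (T4), a chain of rational curves joins them. The existence of a chain of given length and degrees is a first-order condition. By Łoś's theorem it holds in some of the counterexamples, a contradiction.

Now fix $c$, and suppose (2) fails for every $c'$. In the corresponding ultraproduct, $\mathcal Y_\alpha$ and $\mathcal Y_{\alpha'}$ are smooth and projective over $O^*_{\mathfrak p}$ with the same closed fibre. By Hensel's lemma, the given point of $\mathcal Y_{\alpha'}$ is congruent to a point of $\mathcal Y_\alpha$ modulo $\mathfrak p$, and hence modulo $\delta^c$. Łoś's theorem again gives a contradiction. ∎

**Proof of Theorem C(1).** Put $T=k[[s,t]]$ and $F_1=\operatorname{Frac}T$. Let $m\in M(F)$. It is defined over a subfield $L\subset F$ that is finite over $k(\alpha_1,\dots,\alpha_r)$, for some algebraically independent $\alpha_i\in T$ with $\alpha_1=s$.

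Identify $w_i$ with $\alpha_i$. Choose $\Delta$, divisible by $w_1$, such that the normalization $B'$ of $B$ in $L$ is finite étale over $B$ and $m$ extends to $\operatorname{Spec}B'$. Let $\mathcal Y$ be the Weil restriction of $\mathcal X_{B'}$ to $B$. It is smooth and projective. Its geometric fibres are products of fibres of $\mathcal X$, so they are SRC.

The map $L\otimes_{k(\alpha)}F_1\to F$ sends a point of $\mathcal Y_\alpha(F_1)$ to a point of $\mathcal X(F)$ above $m$. So it suffices to prove that $\mathcal Y_\alpha(F_1)\ne\emptyset$.

Let $c,c'$ be as in Lemma 5.1, and put $\delta=\Delta(\alpha)\in\mathfrak m_T$. After a linear change of the variables $s,t$, the element $\delta$ is a unit times a distinguished polynomial in $t$. Weierstrass division gives
$$\alpha'\in k[[s]][t]^r,\qquad\alpha'\equiv\alpha\pmod{\delta^{c'}}.$$
Then $\Delta(\alpha')\ne0$. The fibre of $B'$ at $\alpha'$ is a product of finite extensions of $k((s))(t)$. By hypothesis, $\mathcal Y_{\alpha'}$ therefore has a point $z'$ over $k((s))(t)\subset F_1$.

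Choose a model $S$ of $F_1$ on which $z'$ is a morphism to $\mathbb P^n$. Cover $S$ by finitely many affine opens, each mapped by $z'$ into a standard affine chart. Over each open, form the scheme of vectors $u\in\mathbb A^n$ such that $z'+\delta^cu$ satisfies the equations of $\mathcal Y_\alpha$, with denominators cleared. Let $\mathcal W$ be the disjoint union of these schemes.

By Lemma 5.1(2), Lemma 4.2 applies to $\mathcal W$. On a new model we obtain points $x_\xi\in\mathcal Y_\alpha(F_\xi)$ congruent to $z'$ modulo $\delta^c$ in $\mathbb P^n(R_\xi)$. At any branch $\wp=(\eta,P)$, the points $x_\eta$ and $x_P$ are then congruent modulo $\delta^c$ in $\mathbb P^n(O_\wp)$. By Lemma 5.1(1), the family is compatible. Theorem A finishes the proof. ∎

The following elementary lemma allows singular cubics, here and in §6.

**Lemma 5.2.** *Let $Z$ be a cubic hypersurface in $N\ge4$ variables over a field of characteristic zero. If $Z$ has no rational point, it is geometrically integral and not a cone.*

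*Suppose $Z$ is geometrically integral and not a cone. Let $X\to Z$ be a projective resolution that is an isomorphism over the smooth locus. Then $X$ is SRC. For every extension $L$, either $X_L$ is rational, or $Z(L)$ consists of smooth points and $X(L)/R=Z(L)/R$.*

*Proof.* The vertex of a cone is a rational linear subspace. A geometrically reducible cubic form either has a rational linear factor or is a product of three conjugate linear forms, and in the latter case it defines a cone. This proves the first assertion.

If $Z$ is not a cone, a singular $L$-point is a double point, and projection from it shows that $Z_L$ is rational. So $X$ is either geometrically rational or a smooth Fano cubic. If $Z$ has no singular $L$-point, then every $L$-point and every morphism $\mathbb P^1_L\to Z$ lifts uniquely to $X$. ∎

**Proof of Theorem C(2).** Finite extensions of $k((s))(t)$ are $C_{i+2}$ [Gr]. For nonsingular forms, apply (1) to the universal smooth hypersurface, whose fibres are Fano.

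Suppose a cubic $Z$ in more than $3^{i+2}$ variables has no $F$-point. Spread out the resolution $X\to Z$ of Lemma 5.2 over a $k$-variety $M$, so that every fibre satisfies the hypotheses of the second part of that lemma. By the lemma, a fibre of $X$ has a rational point whenever the corresponding cubic does. So (1) gives $X(F)\ne\emptyset$, a contradiction. ∎

## 6. Proof of Theorem D

Call $K$ a *test field* if it is a branch field or is $\operatorname{Frac}O^h$ for some $O\in\mathcal V$. It is henselian with residue characteristic $p$. Write $O_K$ for its valuation ring and $\Gamma$ for its value group.

By Abhyankar's inequality, $\Gamma$ has rational rank $\rho\in\{1,2\}$, and the residue field of $O^h$ has transcendence degree at most $2-\rho$ over $\mathbb F_p$. A branch field has $\Gamma=\mathbb Z$ and residue field $\mathbb F_q((b))$. In all cases,
$$|\Gamma/e\Gamma|\le e^\rho\ \text{ for all }e\ge1,\qquad\text{and the residue field is }C_{3-\rho}.\tag{4}$$

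We use the familiar construction of a chain of two lines. Let $x,x'$ be nontrivial zeros of a form $f$ of degree $d$. Requiring $f(\lambda x+y)$ and $f(\lambda x'+y)$ to vanish identically in $\lambda$ imposes on $y$ homogeneous equations of degrees
$$1,1,2,2,\dots,d-1,d-1,d.\tag{5}$$
A nonzero solution shows that $x\sim x'$ on the hypersurface $f=0$.

### 6.1 All degrees and all primes

Brauer's theorem [Br] states the following. Suppose that over a field, every diagonal form of degree at most $d$ in $N_1$ variables has a nontrivial zero. Then every system of $m$ forms of degree at most $d$ has a nontrivial zero, once the number of variables exceeds a bound depending only on $d$, $m$ and $N_1$.

**Lemma 6.1.** *There is an integer $N_1(d)$, depending only on $d$, such that every diagonal form of degree $d$ in $N_1(d)$ variables over a test field has a nontrivial zero.*

*Proof.* Write $d=re$ with $r=p^g$ and $p\nmid e$. By (4), the pigeonhole principle and Hensel's lemma, a diagonal form of degree $e$ in $e^3+1$ variables has a nontrivial zero. Solving one equation at a time on disjoint blocks of variables shows that $m$ such forms in $(e^3+1)^m$ variables have a common nontrivial zero. Put $N_0=(e^3+1)^{r^2}$.

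Any finite subset of $O_K$ lies in a regular local subring $R$ that is either $O_\wp$ or the henselization of a local ring of a model. The ring $R/p$ is finite over itself through the $r$-th power map. For a discrete valuation ring this holds because $R/p$ is Artinian and its residue field $\kappa$ satisfies $[\kappa:\kappa^r]=r$. At a closed point it is inherited from $T/p$.

By Nakayama's lemma, the number of generators needed is $[\kappa:\kappa^r]$ times the length of $R/(p,\mathfrak m^{[r]})$. Here $\mathfrak m^{[r]}$ is generated by the $r$-th powers of the elements of $\mathfrak m$. This number is at most $r\cdot r$ in dimension one, and at most $1\cdot r^2$ in dimension two.

So, given $a_1,\dots,a_{N_0}\in O_K$, we can write $a_i\equiv\sum_{l=1}^{r^2}c_{il}^r\omega_l\pmod p$ with $c_{il},\omega_l\in O_K$. For $x_i\in O_K$ we then have
$$\sum_ia_ix_i^d\equiv\sum_l\Bigl(\sum_ic_{il}x_i^e\Bigr)^r\omega_l\pmod p.$$
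The $r^2$ inner forms have a common primitive zero. Hence every diagonal form of degree $d$ over $O_K$ in $N_0$ variables has a primitive zero modulo $p$.

By induction, every such form in $N_0^j$ variables has a primitive zero modulo $p^j$. Indeed, split the variables into $N_0$ equal blocks, and choose in the $l$-th block a primitive vector with value $p^{j-1}b_l$. Combine these vectors using a primitive zero of $\sum b_ly_l^d$ modulo $p$.

Finally, take a diagonal form in $d^2N_0^{2g+1}$ variables with nonzero coefficients. By (4), after scaling the form and its variables, $N_0^{2g+1}$ of the coefficients are units. This subform has a primitive zero modulo $p^{2g+1}$. One partial derivative there is $p^g$ times a unit, so Hensel's lemma gives a nontrivial zero. Since $r,e,g\le d$, the number of variables is bounded in terms of $d$. ∎

**Proof of Theorem D(1).** Let $X$ be defined over $F$ by a diagonal form of degree $d$ in $N$ variables, with nonzero coefficients. Take $N$ large in terms of $d$. Then $X$ is smooth and Fano, and it has points over all test fields by Lemma 6.1. By the same lemma and Brauer's theorem, the system (5) has a nontrivial solution over every branch field. Corollary B gives $X(F)\ne\emptyset$.

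So diagonal forms of each degree over $F$ have nontrivial zeros in a uniformly bounded number of variables. Apply Brauer's theorem again, now over $F$. ∎

### 6.2 Cubic forms

The next lemma extends an argument of Springer [Sp] to valuations that need not be discrete.

**Lemma 6.2.** *Let $d\in\{2,3\}$ and let $K$ be a test field. Assume that $p\neq d$ or that $K$ is a branch field. Then an anisotropic form $f$ of degree $d$ over $K$ has at most $d^3$ variables.*

*Proof.* Write the valuation multiplicatively, and put $\|x\|=|f(x)|^{1/d}$. For independent $x,y$, the polynomial $f(x+\lambda y)$ has degree $d\le3$ and no root, so it is irreducible. Since $K$ is henselian, its roots all have the same absolute value. Therefore its coefficient of $\lambda^j$ has absolute value at most $\|x\|^{d-j}\|y\|^j$. In particular, $\|\cdot\|$ is an ultrametric norm.

This norm has an orthogonal basis. Over a complete discretely valued field that is automatic. If $p\ne d$, fix $x\ne0$ and let $\ell(y)$ be the coefficient of $\lambda$ divided by $d\,f(x)$. Then $\ell$ is linear, $\ell(x)=1$, and $|\ell(y)|\,\|x\|\le\|y\|$. So $Kx$ is orthogonal to $\ker\ell$, and we conclude by induction.

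Group the basis vectors $e_i$ by the class of $|f(e_i)|$ in $\Gamma/d\Gamma$. On the span of one group, scale the vectors and $f$ so that every $f(e_i)$ is a unit. The coefficients of $f$ on this span are integral. For monomials in at most two variables this follows from the bound above, and for the others from evaluating at $e_i+e_j+e_l$. By orthogonality, $f$ takes unit values on primitive vectors, so its reduction is anisotropic.

By (4), there are at most $d^\rho$ groups, each with at most $d^{3-\rho}$ members. ∎

**Proof of Theorem D(2).** Suppose the cubic $Z=\{f=0\}$ has no $F$-point, and let $X\to Z$ be as in Lemma 5.2. By Lemmas 6.2 and 5.2, $X$ has points over all test fields. By Corollary B and Lemma 5.2, it remains to show that any two smooth points $x,x'\in Z(K)$ are $R$-equivalent when $K$ is a branch field. We use tangent hyperplanes, as in Madore [Ma].

Since $N-2>27$, there is a point $y\in Z(K)$ on the tangent hyperplanes at both $x$ and $x'$. By symmetry it suffices to show that $y\sim x$.

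Choose coordinates $(u_0:u)$ on the tangent hyperplane at $x$, with $u\in K^{N-2}$ and $x=(1:0)$. There $f=u_0Q(u)+C(u)$, with $Q$ quadratic and $C$ cubic. Write $y=(y_0:w)$. We may assume $w\ne0$. If $Q(w)=0$, then $C(w)=0$, and the line through $x$ and $y$ lies in $Z$.

Otherwise, use Lemma 6.2 to choose $w'\ne0$ with $Q(w')=0$. On the line through $w$ and $w'$, the rational map $u\mapsto(-C(u):Q(u)u)$ extends to a morphism $\mathbb P^1\to Z$. It sends $w$ to $y$, and it sends $w'$ to a point of the line through $x$ and $(0:w')$. That line either lies in $Z$ or meets $Z$ only at $x$. In both cases $y\sim x$. ∎

### 6.3 Large primes

**Proof of Theorem D(3).** Fix degrees $d_1,\dots,d_m$. We claim that for all large $p$, forms of these degrees in $1+\sum d_j^3$ variables have a common nontrivial zero over every test field.

This is a first-order statement. By the theorems of Chevalley–Warning, Tsen–Lang and Greenberg, it holds over $\mathbb F_q((b))((a))$ and over every field of transcendence degree at most two over $\mathbb F_p$ [Gr].

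Each test field has the same residue field and value group as a henselian field on this list. For a branch field, take $\mathbb F_q((b))((a))$. For $\operatorname{Frac}O^h$, with residue field $\kappa$, take the henselization of $\operatorname{Frac}\kappa[\Gamma]$.

Suppose there were counterexamples with $p\to\infty$. Their ultraproduct and the ultraproduct of these companion fields would be henselian of residue characteristic zero, with isomorphic residue fields and value groups. They would be elementarily equivalent by the Ax–Kochen–Ershov theorem [AK]. This contradiction proves the claim.

Apply the claim to a single form of degree $d$, and to the system (5). The sum of the cubes of the degrees in (5) is
$$d^3+2\sum_{j<d}j^3=\frac{d^2(d^2+1)}2.$$
So for large $p$, our smooth Fano hypersurface has points over all test fields and a single $R$-equivalence class over each branch field. Corollary B gives a rational point, and also weak approximation. ∎

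## References

[AK] J. Ax, S. Kochen, *Diophantine problems over local fields I, II*, Amer. J. Math. 87 (1965); Yu. Ershov, *On the elementary theory of maximal normed fields*, Dokl. Akad. Nauk SSSR 165 (1965).

[BW] O. Benoist, O. Wittenberg, *The tight approximation property*, arXiv:1907.10859.

[Br] R. Brauer, *A note on systems of homogeneous algebraic equations*, Bull. Amer. Math. Soc. 51 (1945).

[CDLR] M. D. Choi, Z. D. Dai, T. Y. Lam, B. Reznick, *The Pythagoras number of some affine algebras and local algebras*, J. reine angew. Math. 336 (1982).

[CT] J.-L. Colliot-Thélène, *Quadrics over function fields in one (and more) variable(s) over a p-adic field*, lecture notes, Bonn, 2009.

[CH] J.-L. Colliot-Thélène, D. Harari, *Dualité et principe local-global pour les tores sur une courbe au-dessus de $\mathbb C((t))$*, Proc. London Math. Soc. 110 (2015).

[C+1] J.-L. Colliot-Thélène, D. Harbater, J. Hartmann, D. Krashen, R. Parimala, V. Suresh, *Local-global principles for tori over arithmetic curves*, arXiv:1906.10672.

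[C+2] The same authors, *Local-global principles for constant reductive groups over semi-global fields*, arXiv:2108.12349.

[COP] J.-L. Colliot-Thélène, M. Ojanguren, R. Parimala, *Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes*, in Algebra, Arithmetic and Geometry (Mumbai, 2000), 2002.

[DGX] Y.-H. Du, B. Guo, S.-Y. Xie, *Algebraic approximation and Oka maps for rationally connected fibrations*, arXiv:2609.11883.

[EP] A. Engler, A. Prestel, *Valued Fields*, Springer, 2005.

[GP] P. Gille, R. Parimala, *A local-global principle for twisted flag varieties*, arXiv:2301.07572.

[Go] A. Gournay, *A Runge approximation theorem for pseudo-holomorphic maps*, Geom. Funct. Anal. 22 (2012).

[Gr] M. Greenberg, *Lectures on Forms in Many Variables*, Benjamin, 1969.

[HHK] D. Harbater, J. Hartmann, D. Krashen, *Applications of patching to quadratic forms and central simple algebras*, Invent. Math. 178 (2009).

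[HHKP] D. Harbater, J. Hartmann, V. Karemaker, F. Pop, *A comparison between obstructions to local-global principles over semiglobal fields*, arXiv:1903.08007.

[HB] D. R. Heath-Brown, *Artin's conjecture on zeros of p-adic forms*, arXiv:1002.3754.

[Hu] Y. Hu, *Weak approximation over function fields of curves over large or finite fields*, Math. Ann. 348 (2010).

[Iz] D. Izquierdo, *Dualité et principe local-global pour les anneaux locaux henséliens de dimension 2*, Algebr. Geom. 6 (2019).

[IL] D. Izquierdo, G. Lucchini Arteche, *Local-global principles for homogeneous spaces over some two-dimensional geometric global fields*, arXiv:2101.08245.

[Ko96] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[Ko04] J. Kollár, *Specialization of zero cycles*, Publ. RIMS 40 (2004); arXiv:math/0205148.

[Le] D. Leep, *The u-invariant of p-adic function fields*, J. reine angew. Math. 679 (2013).

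[Ma] D. Madore, *Équivalence rationnelle sur les hypersurfaces cubiques sur les corps p-adiques*, Manuscripta Math. 110 (2003).

[PS] R. Parimala, V. Suresh, *The u-invariant of the function fields of p-adic curves*, Ann. of Math. 172 (2010).

[Po] F. Pop, *Henselian implies large*, Ann. of Math. 172 (2010).

[Pu] S. Pumplün, *Diagonal forms of higher degree over function fields of p-adic curves*, arXiv:1705.08159.

[RS] M. Roth, J. Starr, *Weak approximation and R-equivalence over function fields of curves*, preprint, 2009.

[Sp] T. A. Springer, *Some properties of cubic forms over fields with a discrete valuation*, Indag. Math. 17 (1955).

[Wu] P. Wu, *Approximation of sections over real curves*, arXiv:2611.41331.

[Zh] H. Zhang, *Weak approximation for homogeneous spaces over some two-dimensional geometric global fields*, arXiv:2112.05557.
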